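\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\tr}{{}^{t}\!}

\begin{document}

\title{Uniformly bounded representations and orthogonalization for
general linear groups over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We determine all irreducible admissible
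representations of $GL_n(F)$, $F$ a non-archimedean local field, which
can be realized by uniformly bounded operators on a Hilbert space. They
are the products of Speh representations twisted by exponents in
$(-\frac12,\frac12)$, subject to one linear equation for each length of
Speh representation that occurs. The Hilbert norm is unique up to
equivalence. Such a representation is similar to a unitary one if and
only if it preserves a non-zero Hermitian form; nothing is assumed about
the number of negative squares of the form. The appendix contains the
estimate for gamma factors used in the construction.

\section{Introduction}

Let $F$ be a non-archimedean local field and $G_n=GL_n(F)$. A smooth
representation $\pi$ of $G_n$, or of a closed subgroup, on a complex
vector space $V$ will be called {\it bounded} if $V$ has a norm, given
by a scalar product, for which $\sup_g\|\pi(g)\|<\infty$. We call such a
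norm a {\it bounded norm}. If $\pi$ is admissible, then $V$ is the space
of smooth vectors of its completion. So the bounded irreducible
representations are the smooth parts of the topologically irreducible,
admissible, uniformly bounded representations on Hilbert spaces. They
form the {\it uniformly bounded dual} of $G_n$.

We write $\nu=|\det|$, and $\pi_1\times\pi_2$ for normalized parabolic
induction. Let $\delta$ be a unitary discrete series representation of
$G_d$ and let $b\ge1$. The {\it Speh representation} $u(\delta,b)$ of
$G_{bd}$ is the unique irreducible quotient of
$$\nu^{(b-1)/2}\delta\times\nu^{(b-3)/2}\delta\times\dots\times
\nu^{-(b-1)/2}\delta .$$
We call $b$ its {\it length}. Our main result describes the uniformly
bounded dual completely.

\begin{theorem}\label{main}
For an irreducible smooth representation $\pi$ of $G_n$ the following
conditions are equivalent:

{\rm (i)} $\pi$ is bounded;

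{\rm (ii)} there are unitary discrete series representations $\delta_i$
of $G_{d_i}$, integers $b_i\ge1$ and real numbers
$\alpha_i\in(-\frac12,\frac12)$ such that
\begin{equation}\label{product}
\pi\cong\nu^{\alpha_1}u(\delta_1,b_1)\times\dots\times
\nu^{\alpha_r}u(\delta_r,b_r)
\end{equation}
and
\begin{equation}\label{balance}
\sum_{i:\ b_i=b}d_i\alpha_i=0\qquad\text{for every }b\ge1 .
\end{equation}
\end{theorem}

\begin{remark}
Every product \eqref{product} with $|\alpha_i|<\frac12$ is irreducible
and determines the multiset of triples $(\delta_i,b_i,\alpha_i)$. By
Tadi\'c's theorem \cite{Tad}, the unitary dual is the part where this
multiset is stable under $\alpha_i\mapsto-\alpha_i$. We do not treat the
fields $\mathbb R$ and $\mathbb C$.
\end{remark}

Along the way we solve the orthogonalization problem for these
representations, that is, we decide which of them are similar to unitary
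ones. Ostrovskii, Shulman and Turowska \cite{OST} proved that a
uniformly bounded representation of any group is unitarizable if it
preserves a non-degenerate form with finitely many negative squares. For
irreducible representations of $G_n$ the finiteness condition can be
dropped.

\begin{theorem}\label{orth}
Let $\pi$ be a bounded irreducible representation of $G_n$ on $V$.

{\rm (a)} All bounded norms on $V$ are equivalent.

{\rm (b)} Every non-zero invariant Hermitian form on $V$ is definite.
Hence the completion of $\pi$ is similar to a unitary representation if
and only if such a form exists.
\end{theorem}

Non-unitarizable uniformly bounded representations are now known to
exist for every non-amenable discrete group \cite{OAI}. Listing them for
a given group is a different problem, which goes back to the work of
Kunze and Stein \cite{KS}. They continued the principal series of
$SL_n(\mathbb C)$ analytically to uniformly bounded representations.
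Stein \cite{Ste} did this for a degenerate series of
$SL_{2m}(\mathbb C)$, and Sally \cite{Sal} for $SL_2$ over local fields.
For $SO_0(n,1)$, $SU(n,1)$ and $Sp(n,1)$ the answer follows from the
work of Cowling \cite{Cow}: a non-trivial irreducible representation has
a uniformly bounded realization exactly when its coefficients vanish at
infinity (see \cite[Section 2]{Nis}). In higher rank, Lafforgue's strong
property (T) \cite{Laf} gives further obstructions near the trivial
representation. As far as we know, the uniformly bounded dual has not
been determined before for any almost simple group of higher rank.

The proof of necessity adapts two methods from the unitary theory:
Bernstein's analysis of the restriction to the mirabolic subgroup
\cite{Ber}, and Tadi\'c's use of unique factorization \cite{Tad}. For
sufficiency we follow the plan of Kunze and Stein, and put a whole
family of representations on one Hilbert space. In length one,
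Rankin--Selberg gamma factors serve as the multipliers, and
\eqref{balance} is what keeps them bounded. In greater length no further
estimate is needed, because a Weyl element outside the mirabolic
subgroup acts by an operator independent of the parameter. The subgroup
used to show this appears in the work of Lapid and Mao \cite{LM} on
models of Speh representations.

\section{Derivatives}\label{S:der}

Let $\cO$ be the ring of integers of $F$, $\varpi$ a uniformizer and $q$
the order of the residue field. Fix a character $\psi$ of $F$ with
conductor $\cO$. We denote the standard row vectors by $\be_i$, the
centre of $G_m$ by $Z_m$, and the upper unipotent group by $N_m$. The
standard character of $N_m$ is $\psi_N(u)=\psi(\sum_i u_{i,i+1})$. The
{\it mirabolic subgroup} $P_m=G_{m-1}\ltimes U_m$ consists of the
matrices with last row $\be_m$; here $U_m\cong F^{m-1}$ is a group of
columns. The symbol $\Ind$ stands for induction of Hilbert space
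representations, normalized by half-densities.

The {\it exponent} $c(\sigma)$ of an irreducible representation with
central character $\omega$ is defined by $|\omega(a)|=|a|^{c(\sigma)}$;
for $G_0$ it is $0$. Exponents add under $\times$, and a bounded
irreducible representation has exponent $0$. By $\pi^+$ we denote the
complex conjugate of the contragredient $\tilde\pi$.

We use the functors of \cite{BZ}, with the shift of \cite{Ber}. For a
smooth $P_m$-module $V$, let $V(U_m)$ be the span of the vectors $uv-v$,
$u\in U_m$. Put $\Psi^-V=V/V(U_m)$, with no twist. Let $\Phi^-V$ be the
$P_{m-1}$-module of $(U_m,\psi_N)$-coinvariants, twisted by
$\nu^{-1/2}$.

For a smooth $P_{m-1}$-module $W$, the module $\Phi^+W$ consists of the
smooth functions $f:G_{m-1}\to W$ which are compactly supported modulo
$P_{m-1}$ and satisfy
$$f(pg)=\nu(p)^{1/2}\,p\,f(g),\qquad p\in P_{m-1}.$$
The last row $x$ of $g$ identifies $P_{m-1}\backslash G_{m-1}$ with
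$F^{m-1}\setminus\{0\}$. The group $G_{m-1}$ acts on $\Phi^+W$ by right
translations, and $u\in U_m$ acts as multiplication by $\psi(xu)$.

The {\it derivatives} of a representation $\pi$ of $G_n$ are
$$\pi^{[0]}=\nu^{1/2}\pi,\qquad
\pi^{[k]}=\Psi^-(\Phi^-)^{k-1}(\pi|_{P_n})\quad(1\le k\le n).$$
The largest $h$ with $\pi^{[h]}\ne0$ is the {\it depth} of $\pi$, and
$\pi^{[h]}$ is the {\it highest derivative}. We need the following known
results.

\medskip
\noindent{\bf (1)} (\cite{BZ}) The functors are exact, and
$V(U_m)\cong\Phi^+\Phi^-V$. Derivatives of representations of finite
length have finite length. The module $(\pi_1\times\pi_2)^{[k]}$ has a
filtration with quotients $\pi_1^{[i]}\times\pi_2^{[j]}$, $i+j=k$.

\medskip
\noindent{\bf (2)} (\cite[Theorem 8.1]{Zel}, \cite{Tad}) The highest
derivative of an irreducible representation is irreducible. If $\delta$
is a representation of $G_d$, then $\nu^\alpha u(\delta,b)$ has depth $d$
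and highest derivative $\nu^\alpha u(\delta,b-1)$. Here $u(\delta,0)$ is
the trivial representation of $G_0$.

\medskip
\noindent{\bf (3)} (\cite[Theorem A]{Ber}) If $\pi$ is irreducible, every
$P_n$-invariant bilinear pairing between $\pi$ and $\tilde\pi$ is a
multiple of the canonical one.

\medskip
\noindent{\bf (4)} (\cite{Zel}, \cite{Tad}) The sum $R$ of the
Grothendieck groups of all $G_n$ is a commutative polynomial ring under
$\times$, and each $\nu^\alpha u(\delta,b)$ is a prime element of $R$.
All products of representations $u(\delta,b)$ and
$\nu^\alpha u(\delta,b)\times\nu^{-\alpha}u(\delta,b)$,
$0<\alpha<\frac12$, are irreducible and unitarizable. Every irreducible
unitarizable representation is such a product.
\medskip

By (4), a product $\pi$ of the form \eqref{product} with complex
$\alpha_i$, $|\re\alpha_i|<\frac12$, is irreducible, since
$\pi\times\pi^+$ is irreducible.

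\begin{lemma}\label{perm}
The class of bounded admissible representations is closed under passing
to subquotients, under $\times$, and under $\pi\mapsto\pi^+$.
\end{lemma}

\begin{proof}
Averaging over a compact open subgroup is a bounded operator of finite
rank. Hence every submodule of $V$ is closed in $V$, and the quotient
seminorm is a norm. On $\pi_1\times\pi_2$ use the norm
$(\int_{GL_n(\cO)}\|f(k)\|^2dk)^{1/2}$. The change of variables which
proves unitarity of induced representations shows that its bound is at
most the product of the two bounds. Finally, $\tilde\pi$ is the smooth
part of the dual Hilbert space.
\end{proof}

\section{Bounded norms and the mirabolic subgroup}

The first lemma is a form of Mackey's imprimitivity theorem for bounded
norms. Fix a continuous choice of a matrix $g_x\in G_{m-1}$ with last
row $x\in F^{m-1}\setminus\{0\}$.

\begin{lemma}\label{mackey}
Let $V$ be a smooth $P_m$-module, $m\ge2$, and let $W=\Phi^-V$.

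{\rm (a)} If $V$ has a bounded norm, then $W$ has a bounded norm such
that, for $f\in\Phi^+W\subset V$,
\begin{equation}\label{indnorm}
\|f\|^2\asymp\int\|f(g_x)\|^2\nu(g_x)^{-1}dx .
\end{equation}
If the norm of $V$ is invariant, so is that of $W$, and \eqref{indnorm}
is an equality.

{\rm (b)} If $\fh$ is an invariant Hermitian form on $V$, there is an
invariant Hermitian form $\fh'$ on $W$ with
$\fh(f,f)=\int\fh'(f(g_x),f(g_x))\nu(g_x)^{-1}dx$ for $f\in\Phi^+W$.
\end{lemma}

\begin{proof}
(a) Put $K=GL_{m-1}(\cO)$. The group $KU_m$ is an increasing union of
compact groups. After averaging we may therefore assume that it acts by
isometries. Let $C$ be a bound for the action of $P_m$.

For a ball $B\subset F^{m-1}$, multiplication by $1_B$ on $\Phi^+W$ is
given by averaging a compact subgroup of $U_m$ against a character. So
it is an orthogonal projection, and functions with disjoint supports are
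orthogonal.

Let $f\in\Phi^+W$ be fixed by an open subgroup $J\subset K$. Then
$B\mapsto\|1_Bf\|^2$ is a $J$-invariant finitely additive measure on the
compact open subsets of the orbit $\be_{m-1}J$. It is thus a multiple of
the Haar measure $|B|$. The multiple depends only on $w=f(1)$, since two
functions with the same value at $1$ agree near $1$. We call this
multiple $\|w\|^2$. This defines a norm on $W$, given by a scalar
product.

Let $g\in G_{m-1}$ and let $B$ be a sufficiently small ball around
$\be_{m-1}g$. The translate of $1_Bf$ by $g$ is supported on $Bg^{-1}$
and has the value $f(g)$ at $1$. Its squared norm is therefore
$\|f(g)\|^2\nu(g)^{-1}|B|$. Hence
\begin{equation}\label{local}
C^{-2}\|1_Bf\|^2\le\|f(g)\|^2\nu(g)^{-1}|B|\le C^2\|1_Bf\|^2 .
\end{equation}
For $g=p\in P_{m-1}$ this gives $\|pw\|\le C\|w\|$. Summing
\eqref{local} over a fine partition of the support of $f$ gives
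\eqref{indnorm}. For an invariant norm we have $C=1$.

(b) Repeat the argument with $\fh(f,f)$ in place of $\|f\|^2$. By
invariance, \eqref{local} becomes an equality.
\end{proof}

\begin{lemma}\label{ergodic}
Let $V$ be a smooth $P_m$-module, $m\ge2$, with a bounded norm and
completion $H$.

{\rm (a)} There is a bounded projection $Q$ on $H$ which commutes with
$P_m$ and whose kernel is the closure of $V(U_m)$.

{\rm (b)} If $Q=0$ and $\Psi^-V$ has finite length, then all irreducible
subquotients of $\Psi^-V$ have positive exponent.
\end{lemma}

\begin{proof}
We may assume that $U_m$ acts by isometries. Let $Q_j$ be the average
over $\varpi^j\cO^{m-1}\subset U_m$. As $j\to-\infty$, these orthogonal
projections decrease strongly to the projection $Q$ onto the
$U_m$-fixed vectors. A vector $v\in V$ lies in $V(U_m)$ if and only if
$Q_jv=0$ for some $j$. So $\ker Q$ is the closure of $V(U_m)$. The range
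and the kernel of $Q$ are both $P_m$-invariant, which proves (a).

Let $z=\varpi\cdot1\in G_{m-1}$, so that $Q_jz=zQ_{j-1}$. If $z$ acts by
$\lambda$ on an irreducible subquotient of $\Psi^-V$, then $\lambda$ is
an eigenvalue of $z$ on $\Psi^-V$. Choose $v\notin V(U_m)$ with
$zv-\lambda v\in V(U_m)$. For some $j_0$ and all $j\le j_0$ we have
$zQ_{j-1}v=\lambda Q_jv$. Therefore
$$\lambda^tQ_{j_0}v=z^tQ_{j_0-t}v,\qquad t\ge0 .$$
If $Q=0$, the right side tends to $0$, because the powers of $z$ are
uniformly bounded. Since $Q_{j_0}v\ne0$, we get $|\lambda|<1$.
\end{proof}

For $1\le h\le n$, let $L_{n,h}\subset P_n$ be the group of matrices
whose last $h$ rows are those of an upper unipotent matrix. A
representation $\sigma$ of $G_{n-h}$ gives a representation
$\sigma\otimes\psi_N$ of $L_{n,h}$. Here $\sigma$ is evaluated on the
upper diagonal block and $\psi_N$ on the lower one.

\begin{proposition}\label{structure}
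Let $\pi$ be an irreducible representation of $G_n$, $n\ge1$, of depth
$h$, on a space $V$ with a bounded norm.

{\rm (a)} The highest derivative $\pi^{[h]}$ has a bounded norm. The
submodule $V^0=(\Phi^+)^{h-1}\pi^{[h]}$ is dense in $V$, and its norm is
equivalent to the one obtained from the norm of $\pi^{[h]}$ by iterating
\eqref{indnorm}.

{\rm (b)} For $0\le k<h$, all irreducible subquotients of $\pi^{[k]}$
have positive exponent.

{\rm (c)} If the norm is invariant, the completion of $\pi$ restricts on
$P_n$ to $\Ind_{L_{n,h}}^{P_n}(\sigma\otimes\psi_N)$, where $\sigma$ is
the unitary completion of $\pi^{[h]}$.
\end{proposition}

\begin{proof}
For $1\le k\le h$ put $V_k=(\Phi^-)^{k-1}V$. By Lemma \ref{mackey} this
$P_{n-k+1}$-module has a bounded norm. Let $H_k$ be its completion, and
$\End H_k$ the algebra of bounded operators commuting with $P_{n-k+1}$.
As there are no derivatives beyond $h$, the module $V_h$ is $\pi^{[h]}$
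with trivial action of $U_{n-h+1}$. In (a) we regard $\pi^{[h]}$ as a
$P_{n-h+1}$-module in this way.

If $T\in\End H_1$, then $(v,\tilde v)\mapsto\langle Tv,\tilde v\rangle$
is a $P_n$-invariant pairing between $\pi$ and $\tilde\pi$. By (3), $T$
is scalar.

Let $k<h$, and let $Q$ be the projection of Lemma \ref{ergodic} on
$H_k$. By \eqref{indnorm}, $\ker Q$ is the space of square-integrable
$H_{k+1}$-valued functions of $x$. An operator from $\End H_{k+1}$ acts
on this space pointwise. Extending it by zero on the range of $Q$, we
embed $\End H_{k+1}$ in $\End H_k$. By induction, each $\End H_k$
consists of scalars. In particular $Q$ is $0$ or $1$, and $Q\ne1$
because $V_{k+1}\ne0$.

So $Q=0$, that is, $\Phi^+V_{k+1}$ is dense in $V_k$ for all $k<h$. This
gives (a), and (c) follows by induction in stages. Lemma
\ref{ergodic}(b) gives (b) for $k\ge1$. For $k=0$ the exponent is $n/2$.
\end{proof}

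\section{Orthogonalization}

\begin{proof}[{\bf Proof of Theorem \ref{orth}}]
We use induction on $n$; the case $n=0$ is trivial. Let $h$ and $V^0$ be
as in Proposition \ref{structure}.

(a) Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be bounded norms. By Proposition
\ref{structure}(a) and the induction hypothesis for $\pi^{[h]}$, they
are equivalent on $V^0$. The norm $(\|\cdot\|_1^2+\|\cdot\|_2^2)^{1/2}$
is also bounded, so $V^0$ is dense for it. Both given norms are
continuous with respect to this third norm, and so the equivalence
extends to $V$.

(b) Let $\fh$ be a non-zero invariant Hermitian form. It is
non-degenerate and identifies $\pi$ with $\pi^+$. The dual norm on
$\pi^+$ thus gives a second bounded norm on $V$. By (a) it is equivalent
to the first, so $\fh$ is continuous. Hence $\fh$ is non-zero on $V^0$.

By Lemma \ref{mackey}(b), the restriction of $\fh$ to $V^0$ is an
iterated integral of an invariant Hermitian form on $\pi^{[h]}$. This
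form is non-zero, and so definite by the induction hypothesis. Thus
$\fh$ is semidefinite on $V^0$, and by continuity on $V$. Being
non-degenerate, it is definite. By (a), the invariant norm it defines is
equivalent to the given one.
\end{proof}

\begin{corollary}
A uniformly bounded admissible representation of $G_n$ of finite length
on a Hilbert space is similar to a unitary one if and only if its smooth
part is a direct sum of irreducible representations $\pi$ with
$\pi\cong\pi^+$.
\end{corollary}

\begin{proof}
Necessity is clear. Conversely, each summand has two bounded norms, one
as a submodule and one as the quotient by the other summands. They are
equivalent, so the projections onto the summands are bounded. Now apply
Theorem \ref{orth}(b) to each summand.
\end{proof}

The next result extends Bernstein's irreducibility theorem from unitary
to bounded representations, by the same use of exponents.

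\begin{proposition}\label{irred}
If $\pi_1$ and $\pi_2$ are bounded and irreducible, then so is
$\pi_1\times\pi_2$.
\end{proposition}

\begin{proof}
Let $\pi_i$ be a representation of $G_{n_i}$ of depth $h_i$. We may
assume that $n_1,n_2\ge1$, and we use induction on $n_1+n_2$.

Let $\sigma$ be an irreducible subquotient of $\pi_1\times\pi_2$, of
depth $k$. It is bounded by Lemma \ref{perm}. So $\sigma^{[k]}$ is
bounded and has exponent $0$. By (1), $\sigma^{[k]}$ is a subquotient of
some $\pi_1^{[i]}\times\pi_2^{[j]}$ with $i+j=k$. By Proposition
\ref{structure}(b), its exponent is positive unless $i=h_1$ and $j=h_2$.

Thus every composition factor of $\pi_1\times\pi_2$ has a non-zero
derivative of order $h_1+h_2$. But
$(\pi_1\times\pi_2)^{[h_1+h_2]}=\pi_1^{[h_1]}\times\pi_2^{[h_2]}$ is
irreducible by the induction hypothesis. By exactness there is only one
composition factor.
\end{proof}

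\section{Analytic families in length one}\label{S:generic}

In this section and the next we fix unitary discrete series
representations $\delta_i$ of $G_{d_i}$, $1\le i\le r$, with
$n=\sum d_i\ge2$. Put
$$\fa=\Big\{\alpha\in\mathbb R^r:\ \sum d_i\alpha_i=0\Big\},\qquad
\cT=\Big\{\alpha\in\fa+i\fa:\ |\re\alpha_i|<\tfrac12\text{ for all }i\Big\}.$$
For $\alpha\in\cT$ and $b\ge1$ consider the irreducible representation
$$\sigma_{\alpha,b}=\nu^{\alpha_1}u(\delta_1,b)\times\dots\times
\nu^{\alpha_r}u(\delta_r,b)$$
of $G_{nb}$. Its central character is unitary and does not depend on
$\alpha$. For $\alpha\in i\fa$ it is unitarizable.

An {\it analytic realization in length $b$} is a family of continuous
representations $\rho_\alpha$, $\alpha\in\cT$, of $G_{nb}$ on one
Hilbert space, with the following properties:
\begin{itemize}
\item $\rho_\alpha(g)$ is holomorphic in $\alpha$;
\item $\|\rho_\alpha(g)\|$ is bounded uniformly in $g$ and locally
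uniformly in $\alpha$;
\item $\rho_\alpha$ is unitary for $\alpha\in i\fa$;
\item the smooth part of $\rho_\alpha$ is isomorphic to
$\sigma_{\alpha,b}$.
\end{itemize}

\begin{lemma}\label{continue}
For $\alpha\in i\fa$ let $\rho_\alpha$ be a unitary completion of
$\sigma_{\alpha,b}$, realized on a fixed Hilbert space. Let
$Y\subset G_{nb}$ satisfy $Y^4=G_{nb}$. Suppose that each function
$\alpha\mapsto\rho_\alpha(y)$, $y\in Y$, extends holomorphically to
$\cT$, with a bound which is uniform in $y$ and locally uniform in
$\alpha$. Then the family extends to an analytic realization.
\end{lemma}

\begin{proof}
A holomorphic function on $\cT$ is determined by its values on $i\fa$.
Writing $g$ as a product of four elements of $Y$, we therefore get a
well-defined holomorphic extension $\rho_\alpha(g)$ with the required
bound. For the same reason it is multiplicative in $g$.

If $g_j\to g$, the matrix coefficients of $\rho_\alpha(g_j)$ converge to
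those of $\rho_\alpha(g)$ on $i\fa$, and so on $\cT$ by Vitali's
theorem. Thus $\rho_\alpha$ is weakly, and hence strongly, continuous.

The average of $\rho_\alpha$ over a compact open subgroup is a
holomorphic family of idempotents on the connected set $\cT$. Its rank
is constant, and it is finite at $\alpha=0$. So $\rho_\alpha$ is
admissible and its character is holomorphic in $\alpha$. This character
agrees with that of $\sigma_{\alpha,b}$ on $i\fa$, and hence on $\cT$.
Since $\sigma_{\alpha,b}$ is irreducible, it is isomorphic to the smooth
part of $\rho_\alpha$.
\end{proof}

\begin{proposition}\label{generic}
There is an analytic realization in length one whose restriction to
$P_n$ is $\Ind_{N_n}^{P_n}\psi_N$ for all $\alpha$.
\end{proposition}

\begin{proof}
Let $\kappa=\Ind_{N_n}^{P_n}\psi_N$ act on
$H=L^2(N_{n-1}\backslash G_{n-1},\psi_N)$. Define $\kappa'$ and $H'$ in
the same way with $\psi_N^{-1}$. For a function $\varphi$ on $G_m$ put
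$\tilde\varphi(g)=\varphi(w_m\tr g^{-1})$, where $w_m$ is the
antidiagonal permutation matrix. Then $I\varphi=\tilde\varphi$ is a
unitary operator from $H$ onto $H'$.

Let $\alpha\in i\fa$. The representation $\pi_\alpha=\sigma_{\alpha,1}$
is tempered and has depth $n$. By Proposition \ref{structure}(c),
restriction of Whittaker functions $W\mapsto W|_{G_{n-1}}$ realizes its
completion as a unitary representation $\rho_\alpha$ on $H$, with
$\rho_\alpha|_{P_n}=\kappa$. The functions $\tilde W$ form the Whittaker
model of $\tilde\pi_\alpha$ with respect to $\psi_N^{-1}$. Hence
$W|_{G_{n-1}}\mapsto\tilde W|_{G_{n-1}}$ extends to an invertible
operator $J_\alpha:H\to H'$, and
\begin{equation}\label{opposite}
\rho_\alpha(\tr p^{-1})=J_\alpha^{-1}\kappa'(p)J_\alpha,\qquad p\in P_n .
\end{equation}

We compute $J_\alpha$ using the Whittaker--Plancherel theorem
\cite{Del}. Let $\varphi\in H$ be compactly supported modulo $N_{n-1}$,
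and let $\tau$ be an irreducible tempered representation of $G_{n-1}$.
Denote by $\hat\varphi(\tau)$ the functional
$$W'\mapsto\int_{N_{n-1}\backslash G_{n-1}}\varphi\,W'$$
on the $\psi_N^{-1}$-Whittaker model of $\tau$. The theorem says that
$\varphi\mapsto\hat\varphi$ extends to a unitary operator from $H$ onto
a direct integral over these $\tau$. By truncation, the formula remains
valid for every $\varphi\in H$ for which the integrals converge
absolutely.

The Rankin--Selberg integrals for the tempered pair $(\pi_\alpha,\tau)$
converge absolutely at $s=\frac12$. There the functional equation of
\cite{JPSS} reads
$$\int\tilde W\,\tilde W'=m_\alpha(\tau)\int W\,W',\qquad
m_\alpha(\tau)=\omega_\tau(-1)^{n-1}\prod_{i=1}^r
\gamma(\tfrac12+\alpha_i,\delta_i\times\tau,\psi),$$
where the integrals are over $N_{n-1}\backslash G_{n-1}$ and
$\omega_\tau$ is the central character. So $I^{-1}J_\alpha$ is
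multiplication by $m_\alpha(\tau)$ in the direct integral.

By Lemma \ref{gamma}, $m_\alpha(\tau)^{\pm1}$ is holomorphic on $\cT$
and bounded, uniformly in $\tau$ and locally uniformly in $\alpha$.
Hence $J_\alpha^{\pm1}$, and with them the operators \eqref{opposite},
extend holomorphically to $\cT$.

It remains to apply Lemma \ref{continue} with
$Y=Z_n\cup P_n\cup\tr P_n$. A matrix with non-zero lower right entry
lies in $Z_nP_n\tr U_n$, and any matrix can be brought to this form by
right multiplication by an element of $U_n$. So $Y^4=G_n$.
\end{proof}

\section{Analytic families of Speh representations}

Let $E_{n,b}\subset P_{nb}$ be the group of matrices which fix each of
the row vectors $\be_n,\be_{2n},\dots,\be_{bn}$. Put
$$S_{n,b}=\Ind_{N_{nb}\cap E_{n,b}}^{E_{n,b}}\psi_N .$$
In particular, $E_{n,1}=P_n$ and $S_{n,1}=\kappa$.

\begin{lemma}\label{Sirr}
The unitary representation $S_{n,b}$ is irreducible for all $n,b\ge1$.
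\end{lemma}

\begin{proof}
We use induction on $n$. The group $E_{1,b}$ is trivial, so let $n\ge2$.
Let $\Lambda$ be the set of indices $i\le nb$ not divisible by $n$. Then
$E_{n,b}=G_\Lambda\ltimes X$, where $G_\Lambda=GL(F^\Lambda)$ and $X$ is
the abelian group of matrices $1+B$ with $B$ supported in the rows
$\Lambda$ and the columns $n,2n,\dots,bn$. Also
$$N_{nb}\cap E_{n,b}=N_\Lambda\ltimes X_0,\qquad
N_\Lambda=N_{nb}\cap G_\Lambda,\quad X_0=N_{nb}\cap X .$$

The characters of $X$ are tuples $\xi=(\xi_1,\dots,\xi_b)$ of row
vectors in $F^\Lambda$, where $\xi_a$ is paired with column $an$ of $B$.
The group $G_\Lambda$ acts on them by right multiplication. The
characters which extend $\psi_N|_{X_0}$ form the affine space
$$\Xi=\{\xi:\ \xi_a-\be_{an-1}\text{ is supported on indices greater than }an
\text{, for all }a\}.$$
The group $N_\Lambda$ acts transitively on $\Xi$. Let
$\xi^0=(\be_{an-1})_a$ and number $\Lambda$ in increasing order. Then
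the stabilizer of $\xi^0$ in $G_\Lambda$ is $E_{n-1,b}$. On
$N_\Lambda\cap E_{n-1,b}$ the character $\psi_N$ of $N_{nb}$ agrees with
the standard character of $N_\Lambda$.

The Fourier transform on $X/X_0$ realizes
$\Ind_{N_\Lambda X_0}^{N_\Lambda X}\psi_N$ on $L^2(\Xi)$. There $X$ acts
by multiplication, and $A\in N_\Lambda$ acts by
$\psi_N(A)$ times the substitution $\xi\mapsto\xi A$. So this
representation is induced from the character $\psi_N\otimes\xi^0$ of
$(N_\Lambda\cap E_{n-1,b})X$. Induction in stages gives
$$S_{n,b}\cong\Ind_{E_{n-1,b}X}^{E_{n,b}}(S_{n-1,b}\otimes\xi^0).$$
Since $E_{n-1,b}X$ is the full stabilizer of $\xi^0$, this is
irreducible by Mackey's theorem and the induction hypothesis.
\end{proof}

\begin{proposition}\label{speh}
For each $b\ge1$ there is an analytic realization in length $b$ whose
restriction to $E_{n,b}$ does not depend on $\alpha$ and is equivalent
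to $S_{n,b}$.
\end{proposition}

\begin{proof}
The case $b=1$ is Proposition \ref{generic}. Let $b\ge2$ and let
$\rho'_\alpha$ be such a realization in length $b-1$. Write $P=P_{nb}$,
$L=L_{nb,n}$ and $E=E_{n,b}$. For $\alpha\in\cT$ put
\begin{equation}\label{Pmodel}
\rho_\alpha=\Ind_L^P(\rho'_\alpha\otimes\psi_N).
\end{equation}

We first put these representations on one space. A coset in
$L\backslash P$ is given by the last $n$ rows of a matrix, taken modulo
upper unipotent row operations; the last of these rows is $\be_{bn}$.
The group $E$ acts transitively on the tuples of the other $n-1$ rows
which are linearly independent modulo $\be_n,\dots,\be_{bn}$. Hence the
$E$-orbit of the identity coset is open and has full measure.

Restriction of functions to $E$ therefore realizes \eqref{Pmodel} on the
space of
$$\Ind_{L\cap E}^E(\rho'_\alpha\otimes\psi_N).$$
The upper diagonal block of an element of $L\cap E$ lies in $E_{n,b-1}$,
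where $\rho'_\alpha$ is unitary and independent of $\alpha$. So this
Hilbert space and the action of $E$ on it do not depend on $\alpha$. By
induction in stages, $\rho_\alpha|_E\cong S_{n,b}$. Each $p\in P$ acts by
a measure-normalized substitution, followed by pointwise application of
operators $(\rho'_\alpha\otimes\psi_N)(l)$ with $l\in L$. Thus
$\rho_\alpha(p)$ is holomorphic in $\alpha$, and its norm is at most
$\sup_g\|\rho'_\alpha(g)\|$.

Now let $\alpha\in i\fa$. By (1) and (2), $\sigma_{\alpha,b}$ has depth
$n$ and highest derivative $\sigma_{\alpha,b-1}$. By Proposition
\ref{structure}(c), the representation \eqref{Pmodel} extends to a
unitary completion of $\sigma_{\alpha,b}$. We denote it again by
$\rho_\alpha$.

Embed $SL_b(F)$ in $G_{nb}$ by letting it act on the coordinates
$n,2n,\dots,bn$. It normalizes $E$. Since $\rho_\alpha|_E=\rho_0|_E$, the
operator $\rho_\alpha(t)\rho_0(t)^{-1}$ commutes with $\rho_0(E)$ for
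each $t\in SL_b(F)$. By Lemma \ref{Sirr} it is a scalar. These scalars
form a character of the perfect group $SL_b(F)$. Hence
$$\rho_\alpha(t)=\rho_0(t),\qquad t\in SL_b(F),\ \alpha\in i\fa .$$

As $b\ge2$, we can choose $t\in SL_b(F)$ which moves the line
$F\be_{bn}$. Then $G_{nb}=Z_{nb}P\cup Z_{nb}PtP$. So Lemma
\ref{continue} applies with $Y=Z_{nb}\cup P\cup\{t\}$.
\end{proof}

\section{The uniformly bounded dual}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
(ii) $\Rightarrow$ (i). Group the factors of \eqref{product} by length;
the order does not matter, since the product is irreducible. By
\eqref{balance}, the product of the factors of length $b$ is either a
unitary character or a representation $\sigma_{\alpha,b}$ as in Section
\ref{S:generic}, with $\alpha\in\cT$. It is bounded by Proposition
\ref{speh}. So $\pi$ is bounded by Lemma \ref{perm}.

(i) $\Rightarrow$ (ii). By Lemma \ref{perm} and Proposition \ref{irred},
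$\Pi=\pi\times\pi^+$ is bounded and irreducible. Since $R$ is
commutative, $\Pi^+\cong\Pi$. So $\Pi$ has a non-zero invariant
Hermitian form, and it is unitarizable by Theorem \ref{orth}.

By (4), $\Pi$ is a product of prime elements $\nu^\alpha u(\delta,b)$ of
$R$ with real $\alpha$, $|\alpha|<\frac12$. The ring $R$ is factorial and
$\pi$ divides $\Pi$. Hence $\pi$ is the product of some of these primes,
which is \eqref{product}.

By (1) and (2), taking the highest derivative $j$ times turns $\pi$ into
the product of the representations $\nu^{\alpha_i}u(\delta_i,b_i-j)$ with
$b_i>j$. This representation is bounded by Proposition
\ref{structure}(a). So its exponent
$$c_j=\sum_{i:\ b_i>j}(b_i-j)d_i\alpha_i$$
vanishes for every $j\ge0$. The sum in \eqref{balance} equals
$c_{b-1}-2c_b+c_{b+1}$, and so it vanishes too.
\end{proof}

A product \eqref{product} is unramified exactly when all $\delta_i$ are
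unramified characters of $F^\times$. So the theorem also describes the
spherical part of the uniformly bounded dual.

\begin{corollary}
An irreducible unramified representation of $G_n$ is bounded if and only
if its Satake parameters can be divided into strings
$$q^{-s+(b-1)/2},\ q^{-s+(b-3)/2},\ \dots,\ q^{-s-(b-1)/2},
\qquad|\re s|<\tfrac12,$$
so that, for each $b$, the numbers $\re s$ of the strings of length $b$
add up to zero.
\end{corollary}

The group $G_3$ already shows both sides of condition \eqref{balance}.
Let $0<\alpha<\frac14$. Denote by $\mathrm{St}_2$ and $1_2$ the Steinberg
and trivial representations of $G_2$. Then
$\nu^\alpha\mathrm{St}_2\times\nu^{-2\alpha}$ is bounded and not
unitarizable. On the other hand, $\nu^\alpha1_2\times\nu^{-2\alpha}$ is
not bounded, however small $\alpha$ is. Its coefficients are
nevertheless bounded, since it acts isometrically on an $L^p$-space of
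the projective plane.

\section{Appendix: An estimate for gamma factors}

We keep the notation of Section \ref{S:generic}. We use the local
Langlands correspondence and its compatibility with the $L$- and
$\varepsilon$-factors of pairs \cite{HT}, \cite{Hen}, \cite{LRS}.

\begin{lemma}\label{gamma}
Let $\tau$ run over the irreducible tempered representations of
$G_{n-1}$. The function
$$\prod_{i=1}^r\gamma(\tfrac12+\alpha_i,\delta_i\times\tau,\psi)$$
and its reciprocal are holomorphic in $\alpha\in\cT$. On each compact
subset of $\cT$ they are bounded uniformly in $\tau$.
\end{lemma}

\begin{proof}
Let $\lambda_i$ and $\lambda$ be the Weil--Deligne representations of
$\delta_i$ and $\tau$, and let $a(\cdot)$ be the Artin conductor. The
$i$-th factor is
$$\varepsilon_i\,q^{-a(\lambda_i\otimes\lambda)\alpha_i}\,
\frac{L(\frac12-\alpha_i,(\lambda_i\otimes\lambda)^\vee)}
{L(\frac12+\alpha_i,\lambda_i\otimes\lambda)},\qquad|\varepsilon_i|=1 .$$
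By temperedness, each $L$-function here is a product of at most $n^2$
factors $(1-\beta q^{-s})^{-1}$ with $|\beta|\le1$. So the quotient of
$L$-functions and its reciprocal are holomorphic and bounded as
required.

It remains to bound $\sum_ia(\lambda_i\otimes\lambda)\alpha_i$. Let
$\mathcal I$ be the inertia group, $\mathcal I^t$ its filtration in the
upper numbering, and $\mathcal N$ the monodromy operator. Then
$$a(\lambda)=\operatorname{codim}(\ker\mathcal N)^{\mathcal I}
+\int_0^\infty\operatorname{codim}\lambda^{\mathcal I^t}\,dt .$$
Choose $t_0$ so that $\mathcal I^t$ acts trivially on all $\lambda_i$ for
$t>t_0$. For such $t$,
$$\operatorname{codim}(\lambda_i\otimes\lambda)^{\mathcal I^t}
=d_i\operatorname{codim}\lambda^{\mathcal I^t}.$$
All dimensions are at most $n^2$, so
$|a(\lambda_i\otimes\lambda)-d_ia(\lambda)|\le n^2(1+t_0)$. Since
$\sum d_i\alpha_i=0$, we obtain
$$\Big|\sum_ia(\lambda_i\otimes\lambda)\alpha_i\Big|
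\le n^2(1+t_0)\sum_i|\alpha_i|,$$
and the right side does not depend on $\tau$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber} J.~Bernstein, $P$-invariant distributions on $GL(N)$ and
the classification of unitary representations of $GL(N)$
(non-archimedean case), in: {\it Lie Group Representations II}, Lecture
Notes in Math. 1041, Springer, 1984, 50--102.

\bibitem{BZ} I.~N.~Bernstein, A.~V.~Zelevinsky, Induced representations
of reductive $p$-adic groups. I, {\it Ann. Sci. \'Ecole Norm. Sup.}
{\bf 10} (1977), 441--472.

\bibitem{Cow} M.~Cowling, Unitary and uniformly bounded representations
of some simple Lie groups, in: {\it Harmonic Analysis and Group
Representations}, Liguori, Naples, 1982, 49--128.

\bibitem{Del} P.~Delorme, Formule de Plancherel pour les fonctions de
Whittaker sur un groupe r\'eductif $p$-adique, {\it Ann. Inst. Fourier}
{\bf 63} (2013), 155--217.

\bibitem{HT} M.~Harris, R.~Taylor, {\it The Geometry and Cohomology of
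Some Simple Shimura Varieties}, Princeton University Press, 2001.

\bibitem{Hen} G.~Henniart, Une preuve simple des conjectures de
Langlands pour $GL(n)$ sur un corps $p$-adique, {\it Invent. Math.}
{\bf 139} (2000), 439--455.

\bibitem{JPSS} H.~Jacquet, I.~I.~Piatetski-Shapiro, J.~A.~Shalika,
Rankin--Selberg convolutions, {\it Amer. J. Math.} {\bf 105} (1983),
367--464.

\bibitem{KS} R.~A.~Kunze, E.~M.~Stein, Uniformly bounded
representations. II, {\it Amer. J. Math.} {\bf 83} (1961), 723--786.

\bibitem{Laf} V.~Lafforgue, Un renforcement de la propri\'et\'e (T),
{\it Duke Math. J.} {\bf 143} (2008), 559--602.

\bibitem{LM} E.~Lapid, Z.~Mao, Local Rankin--Selberg integrals for Speh
representations, {\it Compos. Math.} {\bf 156} (2020), 908--945.

\bibitem{LRS} G.~Laumon, M.~Rapoport, U.~Stuhler, $\mathcal D$-elliptic
sheaves and the Langlands correspondence, {\it Invent. Math.} {\bf 113}
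(1993), 217--338.

\bibitem{Nis} S.~Nishikawa, $\mathrm{Sp}(n,1)$ admits a proper
$1$-cocycle for a uniformly bounded representation, arXiv:2003.03769.

\bibitem{OAI} OpenAI, Unitarizability implies amenability for discrete
groups, preprint, 2026, {\tt github.com/openai/math}.

\bibitem{OST} M.~I.~Ostrovskii, V.~S.~Shulman, L.~Turowska,
Unitarizable representations and fixed points of groups of biholomorphic
transformations of operator balls, arXiv:0811.1759.

\bibitem{Sal} P.~J.~Sally, Jr., Unitary and uniformly bounded
representations of the two by two unimodular group over local fields,
{\it Amer. J. Math.} {\bf 90} (1968), 406--443.

\bibitem{Ste} E.~M.~Stein, Analysis in matrix spaces and some new
representations of $SL(N,\mathbb C)$, {\it Ann. of Math.} {\bf 86}
(1967), 461--490.

\bibitem{Tad} M.~Tadi\'c, Classification of unitary representations in
irreducible representations of general linear group (non-archimedean
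case), {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 19} (1986), 335--382.

\bibitem{Zel} A.~V.~Zelevinsky, Induced representations of reductive
$p$-adic groups. II, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 13} (1980),
165--210.

\end{thebibliography}

\end{document}
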